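\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\newtheorem{reminder}[thm]{Reminder}
\newtheorem{setting}[thm]{Setting}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\V}{\mathbb V}
\newcommand{\cK}{\mathcal K}
\newcommand{\bK}{\overline{\mathcal K}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\Prob}{\mathbf P}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\flux}{flux}

\title{Entire curves in manifolds whose irregularity is one less than the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

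\begin{document}

\begin{abstract}
We prove the Green--Griffiths conjecture for projective manifolds with $q(X)\ge\dim X-1$: if such a manifold is of general type, then none of its entire curves is Zariski dense. It follows that a manifold with $q(X)\ge\dim X-1$ is special in the sense of Campana if and only if it contains a Zariski dense entire curve.

The proof rescales a hypothetical dense curve at a typical point and studies the resulting valuation of the function field. A flatness theorem for differentials of valuation rings controls the singular fibres of the Albanese map.
\end{abstract}

\maketitle
\tableofcontents

\section{Hyperbolicity properties of manifolds with many one-forms}

\subsection{Degeneracy of entire curves}

Green and Griffiths conjectured that every entire curve in a projective manifold of general type is algebraically degenerate, that is, not Zariski dense \cite{GG}. The oldest approach to this problem uses holomorphic one-forms. It leads to the following result, whose first assertion is the Bloch--Ochiai theorem.

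\begin{thm}[\cite{Kaw80,Kaw81,NWY}]\label{thm:NWY}
If a projective manifold contains a Zariski dense entire curve, then its Albanese map is surjective, and has connected fibres. In particular, a normal variety that is finite over an Abelian variety and contains a Zariski dense entire curve is itself an Abelian variety. \qed
\end{thm}

This settles the conjecture when the irregularity satisfies $q(X)\ge\dim X$. Kebekus and Rousseau extended the Bloch--Ochiai theorem to $\mathcal C$-pairs whose augmented Albanese irregularity exceeds the dimension \cite{KR}. In these situations, one-forms see every tangent direction of the variety to which the problem is reduced. Recently, Guo, Hou and Xie proved the conjecture for all surfaces, together with a sharp second main theorem \cite{GHX1,GHX2}. It remains open from dimension three on.

\subsection{Families of curves over Abelian varieties}

This paper treats, in every dimension, the first case where one tangent direction is invisible to one-forms.

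\begin{thm}[Green--Griffiths conjecture for $q\ge\dim-1$]\label{thm:main}
Let $X$ be a projective manifold of general type. If $q(X)\ge\dim X-1$, then every entire curve $\C\to X$ is algebraically degenerate.
\end{thm}

\begin{rem}[Assumptions in Theorem~\ref{thm:main}]
Nothing is assumed about the Albanese variety, the singular fibres of the Albanese map, or the growth of the curve. It suffices that some finite \'etale cover of $X$ has irregularity at least $\dim X-1$.
\end{rem}

\begin{rem}[Comparison with earlier work]
For surfaces, Theorem~\ref{thm:main} is contained in \cite{GHX1}. To our knowledge it is new in every higher dimension, starting with threefolds of irregularity two. The proof does not use \cite{GHX1,GHX2}. We do not obtain one proper subvariety that contains all entire curves, and we do not treat logarithmic or orbifold boundaries.
\end{rem}

We outline the proof. Rescaled at a typical point, a dense entire curve becomes a curve lying over a straight line in the Albanese variety. The closure of this line is a coset of an Abelian subvariety $B$. If $B$ is a proper subvariety, then the family of curves may degenerate along the coset, and the limit curve alone says little. We therefore keep the limits of \emph{all} rational functions, which define a valuation of the function field. A pluricanonical form vanishing on an ample divisor of $B$ excludes, in turn, a larger value group, a transcendental residue field and an infinite algebraic residue field. In the remaining case, $X$ is covered by images of Abelian varieties.

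\subsection{Perspective: Specialness and entire curves}

Campana conjectured that Zariski dense entire curves exist precisely on special manifolds \cite{Cam04}; see \cite[Conj.~1.11]{KR} for the version with boundary. Theorem~\ref{thm:main} confirms this in our range.

\begin{cor}[Campana's conjecture for $q\ge\dim-1$]\label{cor:campana}
A projective manifold $X$ with $q(X)\ge\dim X-1$ is special if and only if it contains a Zariski dense entire curve.
\end{cor}

\subsection{Acknowledgements}

Several ideas are borrowed. The count of jet differentials in Claim~\ref{cl:ode} is a rank-one form of Demailly's \cite{Dem}. Localisation of area goes back to Duval \cite{Duv}, linear limit curves appear in the work of Xie and Yuan \cite{XY}, and measured families of limit curves are central to \cite{GHX1}. The auxiliary polynomial in Lemma~\ref{lem:germ} is modelled on Yamanoi's \cite{Yam}. We use limits of potentials as Eremenko and Sodin do \cite{ES}, and dominant parts of differential polynomials as in \cite{ADH}.

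\subsection{Global conventions}

We write $dd^c=\Delta/2\pi$ and $dA$ for Lebesgue measure. The letters $c$ and $C$ also serve as unspecified positive constants. All fields of functions are countable, so that diagonal subsequences can be taken without further comment. Valuations have arbitrary rank. We use their basic theory \cite[Ch.~3]{ADH} and classical Nevanlinna theory \cite{NW} freely.

\section{Stationary meromorphic functions}

A random object on $\C$ is \emph{stationary} if its law is translation invariant. By the ergodic theorem, a stationary random measure $\mu$ almost surely has a \emph{density} $\lim\mu(\{|t|<R\})/\pi R^2$.

\begin{lem}[Product formula]\label{lem:mean}
Let $a\not\equiv0$ be a stationary meromorphic function that is constant, or whose zeros, poles and $1$-points have finite density. Almost surely, $R^{-2}\log|a(Rt)|\to0$ in $L^1_{\rm loc}$. In particular, the divisor of $a$ has density zero.
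\end{lem}
\begin{proof}
By the second main theorem, $a$ has characteristic $O(R^2)$. The functions in question are therefore relatively compact in $L^1_{\rm loc}$. By the ergodic theorem, they tend to zero in measure.
\end{proof}

The same proof applies to any stationary difference of subharmonic functions with characteristic $O(R^2)$.

\begin{lem}[Germs are as generic as possible]\label{lem:germ}
Let $k\subset\C$ be countable. Let $F/k$ be a finitely generated field with a $k$-derivation, given with a stationary differential $k$-embedding into the meromorphic functions on $\C$. Assume that the zeros of every non-zero element have finite density. Then, almost surely, $\ord_x$ is trivial or divisorial on $F$ for every $x\in\C$.
\end{lem}
\begin{proof}
Let $w_1,\dots,w_N$ be a transcendence basis. Consider a point $x$ where the residue field has transcendence degree at most $N-2$, and let $t$ be centred at $x$. Inverting some $w_i$, assume that all are regular at $x$.

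Each $w=w_i$ satisfies a differential equation over $k$ whose separant does not vanish identically on $w$. By the classical normal form \cite{Mal}, we can write $w=(\text{polynomial})+t^e\zeta$, where $\zeta=\sum_{j\ge1}\zeta_jt^j$ and
\[
\Lambda(t\partial_t)\,\zeta=t\,\Psi\bigl(t,\zeta,t\partial_t\zeta,\dots\bigr).
\]
Here $\Lambda$ and $\Psi$ are polynomials determined by finitely many Taylor coefficients of $w$, and $\Lambda(j)\neq0$ for $j\ge1$. The Taylor coefficients of the $w_i$ thus generate a finitely generated field, of transcendence degree $r\le N-2$. Up to $k$-isomorphism, only countably many such systems of coefficients exist. If the lemma fails, then one of them occurs, with positive probability, on a set of points of positive density.

Take a normal projective model of the coefficient field, and let $D$ bound the poles of the coefficients of $\Psi$. By induction, the poles of $\zeta_j$ are bounded by
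\[
jD+\sum_{i\le j}\lfloor j/i\rfloor\operatorname{div}_0\Lambda(i).
\]
This divisor is superadditive in $j$ and has degree $O(j\log j)$. For fixed $M$, vanishing to order $M\ell$ therefore imposes only $O\bigl(\ell\,(\ell\log\ell)^r\bigr)=o(\ell^N)$ conditions on the polynomials of degree $\le\ell$ in $k[w_1,\dots,w_N]$. Some non-zero polynomial thus has zeros of density $\ge cM\ell$ and poles of density $\le C\ell$. For large $M$, this contradicts Lemma~\ref{lem:mean}.
\end{proof}

\section{Nevanlinna theory on sectors and limit points}

\begin{setting}\label{set}
Let $X$ be a projective manifold of general type. Let $\pi:X\to A$ be a surjection onto a positive-dimensional Abelian variety, with connected fibres and of relative dimension one. Let $f:\C\to X$ be Zariski dense. Write $g=\pi\circ f$, and let $G:\C\to\operatorname{Lie}A$ be a lift of $g$. Fix a countable, algebraically closed field of definition $k_0$.
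\end{setting}

\subsection{The Nevanlinna functions}

The dominant direction of $G'$ may differ between the parts of a large disc. We use sectors to single out one such part.

For $R\gg0$, let $z_R=e^{i\vartheta}R(1-\delta)$ maximise $(1-|z|/R)^3\|G'(z)\|$ on $|z|\le R$, and put $\rho=\delta R\|G'(z_R)\|$. Then $\rho\delta^2\ge cR$. In the coordinate $w$ given by $z=e^{i\vartheta}R(1-\delta e^w)$, let
\[
\Omega_R=\bigl\{-\log2<\operatorname{Re}w<\log(3/2\delta),\ |\operatorname{Im}w|<\pi/6\bigr\}.
\]
This domain contains $z=0$. On it, $1-|z|/R\ge c_0\delta e^{\operatorname{Re}w}$. Hence
\begin{equation}\label{eq:decay}
\|dG/dw\|\le C\rho\, e^{-2\operatorname{Re}w},\qquad\|dG/dw\|_{w=0}=\rho.
\end{equation}
Let $\mathcal G_R$ be the Green function of $\Omega_R$ with pole at $z=0$. Apart from its logarithmic pole, $\delta^{-3}\mathcal G_R$ is $O(e^{3\operatorname{Re}w})$. Along a sequence $R\to\infty$ it converges to a positive function, and $\rho^{-1}dG/dw$ converges to a non-zero holomorphic map. By \eqref{eq:decay}, the measures $\mathcal G_R\|G'\|^2dA$ have mass comparable to $\rho^2\delta^3\ge c\rho^{1/2}$, and their normalisations are tight in the limiting $w$-domain.

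Let $B\subseteq A$ be the smallest Abelian subvariety whose Lie algebra contains the values of the limit map, and let $d=\dim B>0$. After an \'etale base change, $A=B\times P$. Choose a linear coordinate $G_1$ of $G$ for which the limit is not identically zero, and put $T_R=\int\mathcal G_R|G_1'|^2dA$. For a measure $\mu$ and a function $u$ on $\C$, write
\[
[\mu]=\lim T_R^{-1}\int\mathcal G_R\,d\mu,\qquad
\prox(u)=\lim T_R^{-1}\int_{\partial\Omega_R}u\,d\omega_R,
\]
where $\omega_R$ is harmonic measure at $z=0$. These are the normalised counting and proximity functions. Since $\log\rho+\log R=o(T_R)$, the first main theorem holds without error term. The \emph{height} of a meromorphic function $a$ is $[\text{poles of }a]+\prox(\log^+|a|)$.

\begin{rem}[Logarithmic derivatives]\label{rem:ldl}
On the disc $|z|\le(1-c_0\delta/4)R$, we have $\|G'\|\le\rho^C$. Suppose that $a$ has classical characteristic $\le\rho^C$ on this disc. By Poisson--Jensen, $|a'/a|$ is bounded on $\Omega_R$ by $\rho^C$ divided by the distance to a set of at most $\rho^C$ points. Beurling's estimate for harmonic measure gives $\prox(\log^+|a'/a|)=0$. The same holds for higher derivatives.
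\end{rem}

\subsection{Small functions and sections}

\begin{notation}[Fields]
View $K=k_0(X)$ as a field of meromorphic functions on $\C$, through $f$. Let $\cK$ be generated by $k_0(P)$ and the coordinates of $G',G'',\dots$. Its elements have height zero, and it is stable under $\partial=(G_1')^{-1}d/dz$. Put
\[
K_0=\cK\cdot k_0(B),\qquad K_1=\cK\cdot K,\qquad Z=X\times_P\operatorname{Spec}\cK.
\]
The variety $Z$ is smooth and projective over $\cK$, and is fibred in curves over $B_\cK$.
\end{notation}

Let $\theta_j$ be a basis of sections of a very ample bundle on $B$. Choose a Galois alteration $A'\to A$ and an equivariant projective family $X'\to A'$ of stable curves whose quotient is birational to $X$ over $A$. Let $\tau_i$ be a basis of the invariant sections of a high power of an ample bundle of the form $\omega_{X'/A'}\otimes(\text{pull-back from }A')$. The $\tau_i$ generate that bundle, and their ratios generate $K$. On the generic fibre of $\pi$ they span the $m$-canonical forms, for some $m$.

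Since $X$ is of general type, we may assume that there is a non-zero form
\[
\sigma\in H^0(X,\omega_X^m)
\]
that vanishes along the pull-back of an ample divisor $\Theta\subset B$. We view $\sigma$ as a relative form over $A$.

A \emph{section} is a bihomogeneous form in the $\tau_i$ and $\theta_j$ with coefficients in $\cK$ that does not vanish identically along $f$. It has a divisor on $\C$, a Fubini--Study norm and a curvature measure. Every non-zero element of $K_1$ is a ratio of sections, and $\sigma$ is a section up to a factor in $K_0$.

Choose a divisor $\Sigma\subset A$, cut out by a form in the $\theta_j$ with coefficients from $P$. We require that $\pi$ and $X'\to A'$ are smooth and $A'\to A$ is finite \'etale over $A\setminus\Sigma$, and that the preimage of $A\setminus\Sigma$ is hyperbolically embedded in $A'$. The last condition holds once $\Sigma$ contains the images of enough general hyperplane sections. Let $\lambda$ be the Poincar\'e metric of $\C\setminus g^{-1}\Sigma$.

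\begin{lem}[Schwarz lemma]\label{lem:schwarz}
We have $(\tau\circ f)^*\omega_{FS}\le C\lambda^2dA$ and
\begin{equation}\label{eq:GB}
[\lambda^2dA/2\pi]\le[(g^*\Sigma)_{\rm red}]+\prox(\Sigma).
\end{equation}
All elements of $K_1$ have finite height, and Remark~\ref{rem:ldl} applies to them.
\end{lem}
\begin{proof}
If discs in $X'$ lying over $A\setminus\Sigma$ did not form a normal family, then rescaling would give a non-constant entire curve in a stable fibre. The two local coordinates at a node have no zeros on smooth fibres. By Hurwitz's theorem, this curve would avoid the nodes, which is impossible. This proves the first inequality.

Next, $dd^c\log\lambda=\lambda^2dA/2\pi-(g^*\Sigma)_{\rm red}$. If $s_\Sigma$ defines $\Sigma$, then on $\Omega_R$ we have $\lambda\le C/\operatorname{dist}(\cdot,g^{-1}\Sigma)\le\rho^C/\|s_\Sigma\circ g\|$. Jensen's formula gives \eqref{eq:GB}. The same computation on discs bounds the classical characteristics by $\rho^C$.
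\end{proof}

\subsection{Limit points}

Choose $z\in\Omega_R$ at random, with law $T_R^{-1}\mathcal G_R|G_1'|^2dA$, and use $t=G_1-G_1(z)$ as a coordinate near $z$. With probability tending to one, it is defined on any given disc, and $\partial=d/dt$. In this coordinate, record the elements of $K_1$ and the function $\log\lambda$, with the topology of local convergence in measure. Also record the divisors of all sections, the curvature measures and the measures in \eqref{eq:GB}.

These laws are tight. Let $\Prob_0$ be a limit law. It is stationary because $\mathcal G_R$ varies slowly in $t$. For each recorded measure $\mu$, Fatou's lemma shows that the expected density of its limit is at most $[\mu]$. We say that $\mu$ has \emph{no loss} if equality holds. This property passes to measures bounded by $C\mu$. By \eqref{eq:decay}, it holds for curvature forms pulled back from $A$.

Almost surely, the elements of $\cK^*$ have no zeros or poles in the limit, so their limits are constant. The curve $g$ converges to $t\mapsto(b+t\varphi,\text{const})$, where $\C\varphi$ is Zariski dense in $B$ by the choice of $B$. We call $b+\C\varphi$ the \emph{leaf}.

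A \emph{limit point} is a point of the support of $\Prob_0$ with these properties. It is the limit of the data along some sequence $(R_n,z_n)$. Limits of translates of a limit point are limit points. A law on limit points is \emph{admissible} if it is stationary and the divisors of all sections have finite density. The law $\Prob_0$ is admissible.

\begin{notation}[The valuation of a limit point]
Fix a limit point. By Montel's theorem on quasi-normal families, each $a\in K_1$ converges off a discrete set to a meromorphic function $\bar a$, or to $\infty$. The elements with finite limit form the ring of a valuation $v$. Its residue field consists of the functions $\bar a$. We write $n_x(a)$ for the multiplicity at $x\in\C$ of the limit of the divisors of $a$. If $a$ is a unit, then $n_x(a)=\ord_x\bar a$. We write $z_x$ for the multiplicity of the limit of $g^*\Theta$. The density $\zeta$ of the $z_x$ is positive.

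Let $k\subset\C$ be the residue field of $\cK$, and put $\Gamma=v(\cK^*)\otimes\Q$. A value is \emph{new} if it is not in $\Gamma$. Since the leaf is dense, $K_0=\cK(B)$ carries the Gauss valuation, with residue field $\kappa_0=k(B)$.
\end{notation}

We always number the $\tau_i$ and $\theta_j$ so that all $\tau_i/\tau_0$ and $\theta_j/\theta_0$ have finite limits. Under an admissible law, let $\nu(a)$ be the density of the $n_x(a)$. By Lemma~\ref{lem:mean}, it depends only on the class of $v(a)$ modulo $\Gamma$. For a section $s$ of bidegree $(e,e')$, put
\[
\flux(s)=\nu\bigl(s/\tau_0^e\theta_0^{e'}\bigr).
\]
By Lemma~\ref{lem:mean} applied to the $\tau_i/\tau_0$ and $\theta_j/\theta_0$, this is the density of the zeros of $s$ minus the density of its curvature.

\begin{prop}[No concentration]\label{prop:noloss}
\leavevmode
\begin{enumerate}
\item At each limit point, the curvature measures have uniformly bounded mass on unit discs. Their atoms lie in the limit of $g^{-1}\Sigma$.
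\item The divisor $g^*\Sigma$ has no loss, and $\prox(\Sigma)=0$.
\item For every section $s$, the $\Prob_0$-expectation of $\flux(s)$ is at most zero.
\end{enumerate}
\end{prop}
\begin{proof}
The limit of $g^*\Sigma$ is cut out on the leaf by a divisor of $B$. No translate of the leaf lies in this divisor. By compactness of $B$, the limit has a bounded number of points in each unit disc. Lemma~\ref{lem:schwarz} gives (1).

Forms in the $\theta_j$ have flux zero, and their curvature has no loss. The first main theorem gives (2).

The limit of $\log\lambda$ is stationary and bounded above by the logarithm of $C$ over the distance to the punctures. By the proof of Lemma~\ref{lem:mean}, the limits of $\lambda^2dA/2\pi$ and $(g^*\Sigma)_{\rm red}$ have equal density. By (2) and \eqref{eq:GB}, $\lambda^2dA$ has no loss, and hence no curvature measure has loss. Now (3) follows from the inequality $[\text{zeros of }s]\le[\text{curvature of }s]$.
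\end{proof}

\section{A regularity criterion for variations}

Along $f$, the form $\sigma$ is holomorphic on vertical variations and vanishes over $\Theta$. This section shows that the same remains true after normalising and passing to the limit, whatever bubbling occurs.

Fix a limit point, a sequence that converges to it, and a non-principal ultrafilter. Call $x\in\C$ \emph{ordinary} if $\ord_x$ is trivial or divisorial on $\kappa_0$. Under an admissible law, almost surely all points are ordinary. This is Lemma~\ref{lem:germ}, applied after conditioning on the constant limits. Fix an ordinary point $x$.

\subsection{Rings of germs}

A \emph{germ} is a sequence of meromorphic functions on a common disc around $x$, taken modulo the ultrafilter and shrinking of the disc. Let $\cH$ be the ring of uniformly bounded holomorphic germs. Let $\cO\subset\cH$ be the valuation ring of bounded sequences of constants. The \emph{cluster} consists of those $p\in\cO$ that tend to $x$. Evaluation at such a point gives $\cH/(t-p)=\cO$.

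A \emph{coefficient field} is a countable, algebraically closed field $\V$ of germs whose non-zero elements have no zeros or poles, and either tend to $0$, tend to $\infty$, or are units of $\cH$. Its valuation ring is $V=\V\cap\cH$. Evaluation at any point of the cluster is a local injection $V\to\cO$. A field with these properties that is not algebraically closed has an algebraic closure that is a coefficient field. Indeed, discriminants have no zeros, and Newton polygons show that some power of each root is a unit times an element of the field.

If $\ord_x$ is trivial on $\kappa_0$, let $\V_0$ be the algebraic closure of $K_0$. Otherwise the leaf passes at $x$ through a generic point of a prime divisor of $B_k$. It does so transversally, because no divisor is tangent to $\varphi$. Choose \'etale coordinates $x_1,\dots,x_{d-1},\xi\in K_0$ at this point of the special fibre of $B$, such that $\bar\xi$ defines the divisor. Let $\V_0$ be the algebraic closure of $\cK(x_1,\dots,x_{d-1})$. In both cases $\V_0$ is a coefficient field with value group $\Gamma$. In the first case, omit $\xi$ from what follows.

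\begin{lem}[The curve avoids critical points]\label{lem:smooth}
At every point $p$ of the cluster, $f(p)$ lies in the smooth locus of $Z\to B_\cK$.
\end{lem}
\begin{proof}
The kernel of evaluation on $\V_0[\xi]$ is zero, or is generated by some $\xi-c$ with $c\to0$. Such a generator has a simple zero. So $g(p)$ is the generic point of $B_\cK$, or a point of codimension one whose local equation vanishes to order one at $p$. In the second case, that equation is not in the square of the maximal ideal of the regular scheme $Z$ at $f(p)$. The fibre is then regular at $f(p)$, hence smooth.
\end{proof}

\subsection{The criterion}

\begin{reminder}[{\cite[Thms.~6.5.8 and 6.5.20]{GR}}]\label{remi:GR}
Let $V\to\cO$ be a local injection of valuation rings, where $V$ has algebraically closed fraction field. Then the cotangent complex $\mathbb L_{\cO/V}$ is a torsion-free module, placed in degree zero.
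\end{reminder}

For a rational expression $u$ in functions on $Z$, with coefficients in $\V$ and non-zero vertical differential, put $S_u=\sigma/(du)^m$. We always assume that $u$ and $S_u$, evaluated along $f$, have finitely many zeros and poles in the cluster, so that $n_x(u)$ and $n_x(S_u)$ are defined.

\begin{prop}[Variations are regular]\label{prop:var}
Let $\V\supseteq\V_0$ be a coefficient field, and let $u$ have finite limit $\bar u$. If $J$ is a derivation of the ring $\C[[t-x]]$ that kills $\bar\xi$ and the limits of all elements of $V$, then
\[
m\ord_xJ(\bar u)+n_x(S_u)\ge z_x.
\]
\end{prop}

The derivation $J$ is not required to be $\C$-linear.

\begin{proof}
Let $p$ be in the cluster. By Reminder~\ref{remi:GR} and the transitivity triangle for $V\to\cH\to\cO$, the complex $\mathbb L_{\cH/V}\otimes^{\mathbb L}\cO$ is an extension of $\Omega_{\cO/V}$ by $\cO$. It is thus torsion-free and placed in degree zero.

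The class of $d\xi$ in this module is non-zero modulo the maximal ideal. To see this, extend the limit of $V$ to a field of representatives of $\C[[t-x]]$ and use the derivation $\partial/\partial\bar\xi$. It follows that $\mathbb L_{\cH/V[\xi]}\otimes^{\mathbb L}\cO$ is again torsion-free and placed in degree zero. For $M=\Omega_{\cH/V[\xi]}$, this says:
\begin{equation}\label{eq:depth}
\text{$t-p$ is injective on $M$, and $M/(t-p)M$ is a torsion-free $\cO$-module.}
\end{equation}
Consequently, an element of $M$ that is divisible by $(t-p)^e$ in the localisation at the prime $(t-p)$ is already divisible by $(t-p)^e$ in $M$. We can divide successively at distinct points.

By Lemma~\ref{lem:smooth}, there is a relative \'etale coordinate $w$ at $f(p)$. In the localisation of $M$, with $t-p$ inverted, we have $du=(du/dw)\,dw$. Put $e_p=\ord_p(du/dw)$. Since $\sigma/(dw)^m$ is regular and vanishes along $\Theta$,
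\[
m\,e_p+\ord_pS_u\ge\ord_pg^*\Theta.
\]
Write $u=F/Q$, where $F\in\cH$ and $Q$ is the monic polynomial of the poles in the cluster. Let $p$ run through the finitely many points of the cluster where $u$, $S_u$ or $g^*\Theta$ has a zero or a pole. By \eqref{eq:depth}, the element $Q\,dF-F\,dQ\in M$ is divisible by a monic polynomial with roots in the cluster, of degree at least $2\deg Q+\sum e_p$. The composition of the limit map with $J$ factors through $M$. Applying it gives $\ord_xJ(\bar u)\ge\sum e_p$.
\end{proof}

\begin{cor}[New values]\label{cor:new}
Let $a$ be an expression as above, such that $a/\varepsilon$ tends to $0$ or $\infty$ for every $\varepsilon\in\V^*$. Then
\[
m\,n_x(a)+n_x(S_a)\ge z_x.
\]
\end{cor}
\begin{proof}
Write $a=UQ_1/Q_2$, where the $Q_i$ are monic polynomials with roots in the cluster and $U$ has no zeros or poles. For $c\in\C^*$, every non-zero polynomial in $cU$ over $\V$ has exactly one dominant term. Hence $cU$ and $\V$ generate a coefficient field with the same residue field.

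The expression $u=a/cU$ has limit $c^{-1}(t-x)^{n_x(a)}$, and $n_x(S_u)=n_x(S_a)$. Expand this limit in powers of $\bar\xi$ (or of $t-x$), over a field of representatives that contains the limit of $V$. Choose $c$ so that the leading coefficient is transcendental over this countable field. A coefficientwise derivation $J$ then has $\ord_xJ(\bar u)=n_x(a)$, and Proposition~\ref{prop:var} applies.
\end{proof}

\section{Degeneracy of entire curves, proof of Theorem~\ref{thm:main}}

Suppose that $X$ contains a Zariski dense entire curve. By Theorem~\ref{thm:NWY} and the hyperbolicity of curves of genus at least two, we are in Setting~\ref{set}. Note that $K_1/K_0$ has transcendence degree at most one.

\subsection*{Step 1: A differential equation}

\begin{claim}\label{cl:ode}
Every $y\in K$ satisfies a non-trivial algebraic differential equation over $K_0$.
\end{claim}
\begin{proof}
Otherwise $y,\partial y,\dots$ are algebraically independent over $K_0$, and $K_1=\cK(Z)$. Nevanlinna theory with coefficients of height zero attaches a height $\alpha(L)$ to each line bundle on a projective model of $Z$. It is additive, and non-negative on effective bundles. The form $\sigma$ shows that $\alpha(\omega_Z)>0$.

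Blow up the non-smooth locus of $Z\to B_\cK$, and let $E$ be its preimage. A multiple of $\Sigma$ dominates $E$. By Proposition~\ref{prop:noloss}, $E$ has no proximity and no loss. Lemma~\ref{lem:smooth} then gives $\alpha(E)=0$.

Away from $E$, the module $\cO_Z+\cO_Z\cdot\partial\cO_Z$ is an extension of $\omega_Z$ by $\cO_Z$. For large $j$, it continues across $E$ as an extension of $L=\omega_Z(-jE)$ by the structure sheaf. Locally, let $w_1$ lift a generator of $L$, and let $e$ define $E$. Choose $N$ so that $e^N\partial$ maps regular functions into this extension, and put $w_{i+1}=e^N\partial w_i$.

Give $w_i$ weight $i$. The polynomials in $w_1,\dots,w_r$ of weight at most $M$ form a vector bundle, independent of the local choices. It has a filtration whose quotients are line bundles, indexed by the monomials $w^a$, with classes
\[
|a|\,(L+NE)-N\operatorname{wt}(a)\,E.
\]
Let $H$ be ample, put $s=\lfloor M\log r/r\rfloor$, and twist by
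\[
\mathcal T=-s(L+NE)+NME+\lfloor\epsilon s\rfloor H.
\]
For small $\epsilon>0$, we have $\alpha(\mathcal T)<0$.

As $M\to\infty$, the vector $(ia_i/M)_i$ equidistributes in a simplex. In this limit, $(|a|-s)/s$ and $(M-\operatorname{wt}(a))/s$ are $O(1/\log r)$ in every $L^p$ with $p<\infty$. For large $r$, most twisted quotients are therefore close to $\epsilon sH$. These have $h^0\ge c\,s^{d+1}$ and $h^1=0$, with $c$ independent of $r$. The $L^p$-bound shows that the remaining quotients contribute an arbitrarily small multiple of $s^{d+1}$ to the average of $h^1$. Since $h^0\ge\sum h^0-\sum h^1$ for a filtered bundle, the twisted bundle has a non-zero section.

By algebraic independence, this section does not vanish along $f$. Remark~\ref{rem:ldl} and $\alpha(E)=0$ give $\alpha(\mathcal T)\ge0$, a contradiction.
\end{proof}

\subsection*{Step 2: The value group}

Consider any valuation of $K_1$ that extends the valuation of $K_0$ at a limit point and has new values. The space $(v(K_1^*)\otimes\Q)/\Gamma$ is then a line. Write $\langle s\rangle$ for the class of $s/\tau_0^e\theta_0^{e'}$. Write $\varpi$ for the class of $\tau_0/(d\log a)^m$, where $a$ is any element with new value.

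\begin{claim}\label{cl:orient}
The class $\varpi$ is independent of $a$. Either $\varpi=0$, or $\langle s\rangle$ is a non-negative multiple of $\varpi$ for every section $s$.
\end{claim}
\begin{proof}
Extend scalars to $\overline{K_0}$, and pull the stable family back to its valuation ring. The valuation is centred at a closed point of the special fibre. There, $\tau_0$ generates $\omega^m$ up to a constant factor.

If the centre is a node $ww'=\varepsilon$ and $v(w)$ is new, then $\tau_0/(d\log w)^m$ has class zero. If $v(w)$ is not new, inserting a rational curve at the node makes the centre smooth, and $\tau_0$ remains a generator.

At a smooth centre, choose an \'etale coordinate $w$ and translate it so that $v(w)$ is new and positive. By Weierstrass preparation in the henselisation, every regular function is a constant times a unit times a product of factors $w-c$. Each factor has class $0$ or the class of $w$, while $\tau_0/(d\log w)^m$ has $m$ times the class of $w$.

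In all cases, an element $a$ with new value is $cw^j(1+h)$ with $j\neq0$ and $v(h)>0$. Since $w\,d/dw$ does not lower values, $d\log a/d\log w$ is a unit.
\end{proof}

Under any admissible law, Corollary~\ref{cor:new} shows that
\begin{equation}\label{eq:flux}
\nu\bigl(\langle\sigma\rangle+\varpi\bigr)\ge\zeta>0
\end{equation}
at almost every limit point with new values. There are two cases.
\begin{enumerate}
\item[(a)] If $\varpi=0$, then $\flux(\sigma)\ge\zeta$.
\item[(b)] If $\varpi\ne0$, then $\flux(s)\ge\zeta\cdot\langle s\rangle/(\langle\sigma\rangle+\varpi)\ge0$ for all sections $s$.
\end{enumerate}
At limit points without new values, all fluxes vanish.

\begin{claim}\label{cl:values}
$\Prob_0$-almost surely, there are no new values.
\end{claim}
\begin{proof}
We have $\flux(\sigma)\ge0$ in every case. By Proposition~\ref{prop:noloss}(3), case (a) has probability zero. All fluxes are then non-negative, so they vanish almost surely, by the same proposition. But in case (b), some section has $\langle s\rangle\ne0$ and hence positive flux.
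\end{proof}

\subsection*{Step 3: Uniform bounds}

Fix a $\Prob_0$-typical limit point, and let $F$ be the residue field of $K_1$. In Steps 3 and 4 we assume that $F$ is transcendental over $\kappa_0$. It is then the function field of a curve $\overline C$ over $\kappa_0$.

For a section $s$, choose a root $\varepsilon$ of an element of $\cK^*$ with the value of $s/\tau_0^e\theta_0^{e'}$. Let $U_s$ be the limit of $\log(\|s\|/|\varepsilon|)$. Then $dd^cU_s$ is the limit divisor of $s$ minus the limit curvature. By Lemma~\ref{lem:mean}, the mean of $|U_s|$ on discs of radius $R$ with fixed centre is $o(R^2)$.

\begin{claim}\label{cl:uniform}
For every section $s$, the means of $|U_s|$ on unit discs are bounded.
\end{claim}
\begin{proof}
For a closed point $p\in\overline C$, compose $v$ with $\ord_p$. Claim~\ref{cl:orient} applies to this valuation. Write $o_p(s)\in\Q$ and $\varpi_p\in\Q$ for the resulting classes. For all but finitely many $p$ we have $\varpi_p=m$, and then $o_p\ge0$ on all sections.

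Let $m_p\ge0$ be a Weil function of $p$, evaluated along the limit curve. Call a term \emph{negligible} if it is bounded by a Weil function of a divisor of $B$. Such terms have uniformly bounded means on unit discs. Up to negligible terms,
\begin{equation}\label{eq:weil}
U_s=-\sum_po_p(s)\,m_p,\qquad\min(m_p,m_{p'})=0\quad\text{for }p\ne p'.
\end{equation}

Suppose that the claim fails for some section. Choose a finite set $\mathcal F$ of sections that contains this one, contains $\sigma$, and contains a section with $o_p\ne0$ for each $p$ with $\varpi_p\le0$. Put $U=\sum_{s\in\mathcal F}|U_s|$, and choose centres $t_j$ of unit discs on which the mean of $U$ tends to infinity. For a small $\eta>0$, let $R_j$ be the largest radius at which the mean of $U$ on $|t-t_j|<R_j$ is at least $\eta R_j^2$. Then $R_j\to\infty$.

The negative part of $dd^cU_s$ is uniformly bounded on unit discs, by Proposition~\ref{prop:noloss}. For $s\in\mathcal F$, the functions $R_j^{-2}U_s(t_j+R_jt)$ therefore subconverge in $L^1_{\rm loc}$ to functions $W_s$, not all zero. The negative part of $dd^cW_s$ has bounded density, and the mean of $|W_s|$ on $|t|<R$ is at most $\eta R^2$ for $R\ge1$.

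By \eqref{eq:weil}, an arbitrary section $s'$ satisfies $U_{s'}\ge-CU$ where some $W_s\neq0$, and $U_{s'}\le CU$ everywhere, up to negligible terms. Its rescaled potential is thus relatively compact as well, so it has $O(R_j^2)$ zeros on these discs. Translating by $t_j+R_jt$ with random $t$ and passing to the limit therefore gives admissible laws, conditionally on $t$. The curvature has no loss in this limit. Hence the absolutely continuous part of $dd^cW_s$ at $t$ is at least the conditional expectation of $\flux(s)$.

Where $W_s\ne0$, the new limit points carry the composite valuation of one of the finitely many $p$ with $o_p(s)\neq0$. For $s=\sigma$, (a) and (b) give
\begin{equation}\label{eq:strict}
dd^cW_s\ge c\,dA\quad\text{on }\{W_s\ne0\},
\end{equation}
with $c>0$ independent of $\eta$.

We show that \eqref{eq:strict} forces $W_s=0$. The absolutely continuous part of a Laplacian vanishes almost everywhere on a level set \cite{APR}, so $W_s$ is subharmonic. Suppose that $W_s(t_0)>0$. By Kato's inequality, $(W_s-c'|t-t_0|^2)^+$ is subharmonic for a constant $c'>0$ depending only on $c$. The maximum of $W_s$ on $|t-t_0|=R$ is then at least $c'R^2$, which is impossible for small $\eta$. So $W_s\le0$. It is constant by Liouville's theorem, and zero by \eqref{eq:strict}.

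In particular, $W_\sigma=0$. For any other $s\in\mathcal F$, the points $p$ that occur on $\{W_s\neq0\}$ then have $o_p(\sigma)=0$, by \eqref{eq:weil}. By \eqref{eq:flux}, they fall under case (b). So \eqref{eq:strict} holds for $s$ as well, and all $W_s$ vanish. This is a contradiction.
\end{proof}

\subsection*{Step 4: The residue field is algebraic}

\begin{claim}\label{cl:alg}
The field $F$ is algebraic over $\kappa_0$.
\end{claim}
\begin{proof}
Otherwise, choose $u\in K_1$ with transcendental limit. By Claim~\ref{cl:uniform}, the translates of our limit point have compact closure, and $\bar u$ stays transcendental over $\kappa_0$ on this closure. By Claim~\ref{cl:ode}, $u$ and its derivatives satisfy a relation over $K_0$. Normalising it and passing to the limit shows that $F_\infty=\kappa_0(\bar u,\partial\bar u,\dots)$ has finite transcendence degree $r\ge1$ over $\kappa_0$. This field is then finitely generated.

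Choose a point of the closure where $r$ is smallest. By minimality, a differential polynomial in $\bar u$ that is non-zero there stays non-zero on all limits of its translates. By compactness, each non-zero element of $F_\infty$ has boundedly many zeros and poles per unit disc. It is also uniformly bounded outside discs of any fixed radius around a set with boundedly many points per unit disc.

Take an invariant law on this smaller orbit closure, and a typical point for it. The law is admissible, and Lemma~\ref{lem:germ} applies to $F_\infty$.

For $x\in\C$, let $O_x\subset F_\infty$ be the ring of $\ord_x$. Let $\Lambda_x\subset\Omega_{F_\infty/\kappa_0}$ be the $O_x$-module generated by $dO_x$. Since $\ord_x$ is trivial or divisorial, $\Lambda_x$ is free of rank $r$. It is stable under $\partial$.

If $\ord_x$ is non-trivial, differentiation produces an element of order one. So $\C[[t-x]]$ is formally smooth over $O_x$, and every linear form on $\Lambda_x$ extends to a derivation $J$ as in Proposition~\ref{prop:var}. Consequently $d\bar u\in\mathfrak m_x^{e_x}\Lambda_x$ for an integer $e_x$ with
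\[
m\,e_x+n_x(S_u)\ge z_x.
\]
If $\ord_x$ is trivial, the same inequality holds with $e_x=0$.

The wedge product $\Xi=d\bar u\wedge d\partial\bar u\wedge\dots\wedge d\partial^{r-1}\bar u$ is non-zero. Being a Wronskian, it has order at least $re_x$ in $\det\Lambda_x$. Write $\partial\Xi=\beta\,\Xi$ with $\beta\in F_\infty$. Then $\beta$ has at most simple poles, with real residues $\operatorname{Res}_x\beta\ge re_x$. The value of $S_u$ is not new, so $\nu(S_u)=0$. The residues in a square of side $R$ thus add up to at least $cR^2$.

On the other hand, the boundary of the square can be moved by a bounded distance to a contour of length $O(R)$ on which $\beta$ is uniformly bounded. This contradicts the residue theorem.
\end{proof}

\subsection*{Step 5: The residue field is finite}

We return to a $\Prob_0$-typical limit point. The algebraic closure $\bK$ consists of germs on every disc, with constant limits. Germs that are algebraic over $K_1$ have bounded valence, so $v$ extends to them.

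We need one estimate. If $\varepsilon\in\cK^*$, then $\varepsilon$ and $1/\varepsilon$ have characteristic $o(\rho^2)$ on fixed discs in the coordinate $w$. Poisson--Jensen and the weak $(1,1)$ bound for the Beurling transform show that the first two $w$-derivatives of $\log\varepsilon$ are $o(\rho^2)$ in measure. Therefore
\begin{equation}\label{eq:slope}
v(\partial^2\log\varepsilon)>0.
\end{equation}

\begin{claim}\label{cl:finite}
The residue field of $\bK K_1$ is finite over $\bar k(B)$.
\end{claim}
\begin{proof}
Otherwise, the residue field of $\bK(B)(y)$ is infinite over $\bar k(B)$ for some $y\in K$. Choose $x$ such that $\ord_x$ is trivial on $\kappa_0$ and $y$ has no poles near $x$. Then $E=\V_0$ is the algebraic closure of $K_0$. By Claims~\ref{cl:values} and \ref{cl:alg}, $E(y)/E$ is immediate.

The decomposition group of $E/\bK(B)$ is the absolute Galois group of $\bar k(B)$, and it commutes with $\partial$. No open subgroup preserves the valuation of $E(y)$, since otherwise the residue field would be finite. We can therefore choose $e_i\in E$ and elements $\gamma_i$ of this group with $v(y-e_i)>v(y-\gamma_ie_i)$. Let $\varepsilon_i$ be a root of an element of $\cK^*$ with value $v(y-\gamma_ie_i)$, and let $\eta_i\ne0$ be the limit of $(\gamma_ie_i-e_i)/\varepsilon_i$.

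We make these choices inductively, with $\gamma_i$ fixing all earlier $e_j$ and $\eta_j$. The values $v(\varepsilon_i)$ then increase strictly. The $\gamma_i$-conjugates of $\eta_i$ add up to zero, so $\eta_i$ is not fixed by $\gamma_i$. Hence the $\eta_i$ are linearly independent over $\bar k$, and so over $\C$.

Let $Q(y)=0$ be the equation of Claim~\ref{cl:ode}, of order $r$. Let $\overline Q_i(Y)$ be the limit of the differential polynomial $Q(e_i+\varepsilon_iY)$, after division by an element of $\bK$ that makes its largest coefficient a unit. Applying $\gamma_i$ gives
\begin{equation}\label{eq:galois}
(\gamma_i\overline Q_i)(Y)=\overline Q_i(Y+\eta_i).
\end{equation}
Evaluate the coefficients at $x$, and write $Q(y+Y)=\sum_{l\ge1}H_l(Y)$ with $H_l$ homogeneous of degree $l$ in the $r$-jet of $Y$. Since $(y-e_i)/\varepsilon_i\to0$, the polynomial $\overline Q_i$ at $x$ is also the normalised limit of $\sum H_l(\varepsilon_iY)$.

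Put $\lambda_i=(\partial\log\varepsilon_i)(x)$. By \eqref{eq:slope}, the jet of $\varepsilon_i$ is that of $\varepsilon_i(x)e^{\lambda_i(t-x)}$ times a germ tending to $1$. For $j>i$, differentiating the roots of $\varepsilon_j/\varepsilon_i$ shows that $(\lambda_j-\lambda_i)^N\varepsilon_j/\varepsilon_i\to0$ for all $N$. So the largest degree occurring in $\overline Q_j$ is at most the smallest degree occurring in $\overline Q_i$.

For large $i$, all $\overline Q_i$ are thus homogeneous of one degree $l\ge1$. Comparing top-degree terms in \eqref{eq:galois} gives $\overline Q_i(Y+\eta_i)=\overline Q_i(Y)$. The jet of $\eta_i$ therefore lies in the kernel of the symmetric multilinear form of $\overline Q_i$. Passing to a subsequence, we are in one of two cases.

\emph{All $\lambda_i-\lambda_1$ have finite limits $c_i\in k$.} The jets of the functions $e^{c_it}\eta_i$ then lie in the kernel of a single non-zero multilinear form. But these functions are linearly independent. For equal $c_i$ this was shown above. A shortest relation involving distinct $c_i$ would make some $e^{ct}$ with $c\neq0$ algebraic over $\kappa_0$, and its norm would be a non-constant function on $B$ without zeros or poles. The Wronskian of $r+1$ of these functions is thus an exponential times a non-zero element of $\overline{\kappa_0}$. It does not vanish at $x$, a contradiction.

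\emph{All differences $\lambda_i-\lambda_j$ are infinite.} Polarise $H_l$ and write
\[
H_l\bigl(e^{X_1(t-x)},\dots,e^{X_l(t-x)}\bigr)=\sum_I\chi_I(X_1)\prod_{j>1}(X_j-X_1)^{I_j}.
\]
Some $\lambda_i$ is at infinite distance from all roots of the non-zero $\chi_I$. The corresponding polynomial for $\overline Q_i$ then depends only on the differences $X_j-X_1$. The kernel of its multilinear form is therefore stable under multiplication by every $e^{ct}$. Since $\eta_i(x)\ne0$, it contains all jets. This contradicts $\overline Q_i\neq0$.
\end{proof}

\subsection*{Step 6: End of proof}

The leaf lifts to a Zariski dense entire curve in the finite cover of $B$ given by Claim~\ref{cl:finite}. By Theorem~\ref{thm:NWY}, this cover is an isogeny $B'\to B$. Lift $g$ accordingly. Then $\bK(B')K_1$ is an immediate extension of $\bK(B')$.

\begin{claim}\label{cl:gaga}
Each $y=\tau_i/\tau_0$ lies in $\bK(B')$.
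\end{claim}
\begin{proof}
Let $L=H^0(B',\ell\Theta)\otimes\bK$, viewed as a space of functions. By Proposition~\ref{prop:noloss}(1), the limit of the poles of $y$ is bounded along the leaf by a fixed divisor of $B'$. The finite limits of elements of $L+Ly$ therefore lie in $H^0(B',(\ell+C)\Theta)$. For large $\ell$, this space has dimension less than $2\dim L$.

Suppose that $y\notin\bK(B')$, so that the sum $L+Ly$ is direct. Call a basis \emph{good} if it consists of units with linearly independent limits. Then $L$ has a good basis and $L+Ly$ has none. A good basis can be extended whenever a further vector has a best approximation in its span. Hence there is a subspace containing $L$, with a good basis, in which some vector of $L+Ly$ has no best approximation.

Write the differences between this vector and the elements of the subspace as
\[
a(c)=q(c)\,y-p(c),\qquad c\in\bK^N,
\]
where $p$ and $q$ are affine in $c$, take values in $L$, and $q(c)\neq0$. The non-empty sets $\{c:v(a(c))\ge\gamma\}$ are nested balls with empty intersection.

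Let $\hat c$ lie in all these balls over a maximal immediate extension of $\bK$. By model completeness of algebraically closed valued fields, there are $c_j\in\bK^N$ such that each equation and each valuation inequality over $\bK$ that holds for $\hat c$ holds for almost all $c_j$. We may assume that $v(a(c_j))$ increases strictly. We may also assume that the normalised limits of $a(c_j)$ and $q(c_j)$ converge projectively, to non-zero rational functions $\bar a$ and $\bar q$ on $B'$.

Pass to a sufficiently sparse subsequence of $(R_n,z_n)$, and use $c_j$ at its $j$-th term. This gives a tuple of germs $c$ with $\bK(c)\cong\bK(\hat c)$ as valued fields. At every $x$, these germs and $\V_0$ generate a coefficient field with value group $\Gamma$. Because $v(a(c_j))$ increases strictly, $a(c)/\varepsilon$ tends to $0$ or $\infty$ for each non-zero $\varepsilon$ in this field. Corollary~\ref{cor:new} gives
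\[
m\ord_x\bar a-m\ord_x\bar q+n_x(S_y)\ge z_x\qquad\text{for all }x\in\C.
\]
The left side is the divisor, along the leaf, of a non-zero rational function on $B'$. It has density zero, while the right side has positive density.
\end{proof}

Claim~\ref{cl:gaga} shows that $K\subseteq\bK(B')$. So a non-constant rational image of the Abelian variety $B'_{\bK}$ passes through the generic point of $X$. This is impossible on a variety of general type, and Theorem~\ref{thm:main} follows. \qed

\section{Specialness, proof of Corollary~\ref{cor:campana}}

Under either condition, the Albanese map $X\to A$ is surjective with connected fibres, by Theorem~\ref{thm:NWY} and \cite{Cam04}. If it is birational, then both conditions hold. Otherwise its general fibre is a curve.

\subsection*{Fibres of genus at least two}

We show by induction on $\dim X$ that neither condition holds. If $X$ is of general type, this is Theorem~\ref{thm:main}.

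If it is not, the general fibres of the Iitaka fibration have positive dimension and Kodaira dimension zero. By subadditivity for families of curves \cite{Vie}, they do not contain the Albanese fibres. They are therefore birational to Abelian varieties, isogenous to a fixed $B\subseteq A$ \cite{Kaw81}. After an \'etale base change, $A=B\times P$ and the generic fibre has infinitely many points over $\overline{\C(P)}(B)$. By the theorem of Manin and Grauert \cite{Sam}, it is constant along $B$. So $X$ is birational to $B\times X_1$, where $X_1\to P$ is again a family of curves of genus at least two. Both conditions pass to \'etale covers and to $X_1$, and induction applies.

\subsection*{Fibres of genus at most one}

Here known results suffice. Suppose that all fibre components over some divisor of $A$ are multiple. Then $X$ is not special \cite{Cam04}. It has no dense entire curve either: by \cite{Yam}, a dense curve in $A$ meets every subset of codimension two with negligible counting function, and its reduced counting function for a reduced divisor is asymptotic to the height.

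Suppose that there is no such divisor. A fibration of general type on $X$ contracts the special Albanese fibres. Its pluricanonical forms then descend to holomorphic tensors on $A$, which are constant. So $X$ is special.

A general Zariski dense line $\C\to A$ avoids any given subset of codimension two and is transversal to the discriminant. It pulls $X$ back to a ruled or elliptic surface over $\C$ without multiple fibres. Such a surface is dominated by $\C\times\C$ over $\C$, compare \cite[Sect.~3]{BL}. Interpolation on a discrete set now gives a section whose image in $X$ is Zariski dense. \qed

\end{document}
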